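# Open groupoids have Haar systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every second countable locally compact groupoid with open range map has a continuous Haar system. This answers a question of Williams and proves a conjecture of Deitmar. Only the unit space is assumed to be Hausdorff. We also prove that Haar systems extend from closed invariant subsets. The proof constructs invariant measures over the Borel structure of the unit space, where the fibres acquire enough points, and then descends them to continuous families.

## 1. Introduction

A *locally compact groupoid* is a topological groupoid $G$ that is covered by locally compact Hausdorff open sets and whose unit space $X$ is Hausdorff. Write $r,s$ for the range and source maps. The space $X$ is locally compact, and the fibres $G^u=r^{-1}(u)$ are locally compact Hausdorff [Tu, Prop. 2.8]. A *Haar system* is a family of Radon measures $\lambda^u$ on $G^u$, $u\in X$, such that:

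* **(H1)** $\operatorname{supp}\lambda^u=G^u$ for all $u$;
* **(H2)** $g\lambda^{s(g)}=\lambda^{r(g)}$ for all $g\in G$;
* **(H3)** $u\mapsto\int_W f\,d\lambda^u$ is continuous for every Hausdorff open $W\subset G$ and every $f\in C_c(W)$.

For Hausdorff $G$ this is Renault's definition [R1], on which the construction of groupoid $C^*$-algebras rests. A Haar system can exist only if $r$ is open [Se]. Indeed, for Hausdorff open $W$, the set $r(W)$ is the union of the open sets $\{u:\lambda^u(f)>0\}$ with $0\le f\in C_c(W)$.

Williams [W] asked whether openness is sufficient. Deitmar [D] observed that it fails for the pair groupoid of a compact space that is not the support of a Radon measure. He conjectured that it is sufficient for second countable Hausdorff groupoids.

### Previous results

Existence is classical for locally compact groups and their actions, for étale groupoids and for Lie groupoids. For second countable Hausdorff groupoids with open range map, the following was also known.

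* Haar systems exist on group bundles (Renault [R2, Lemma 1.3]).
* They exist on transitive groupoids (Seda; see [W, Prop. 3.4]) and on proper principal groupoids (Blanchard [B]; see [W, Prop. 3.1]).
* Existence is preserved by equivalence of groupoids (Williams [W, Thm. 2.1]).
* If the isotropy bundle is itself open over $X$, and the principal quotient of $G$ has a Haar system, then so does $G$ (Deitmar [D]).

Hahn [Ha] constructed Haar measures on measure groupoids, with no continuity. Recently Ishiki [I] assigned to every nonempty compact metric space an isometry-invariant probability measure of full support, continuously for Gromov–Hausdorff convergence. That is an analogue of our problem in which the fibres and their symmetry groups are compact. To our knowledge, the conjecture itself has remained open.

### Results

**Theorem A.** *A second countable locally compact groupoid has a Haar system if and only if its range map is open. The same holds for every locally second countable, locally compact groupoid with paracompact unit space, and in particular for every metrizable locally compact groupoid.*

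**Theorem B.** *Let $G$ be a second countable locally compact groupoid with open range map, and let $Y\subset X$ be closed and invariant. Every Haar system on $G|_Y=r^{-1}(Y)$ extends to a Haar system on $G$.*

There is no assumption of amenability, properness, finite dimension or continuity of the isotropy. In particular, every second countable locally compact Hausdorff groupoid with open range map has a full $C^*$-algebra. By the equivalence theorem [MRW], its Morita class depends only on the topological groupoid.

### Method

The strategy resembles Henry's proof of localic Gelfand duality [He]. There, an open (locally positive) metric locale may have no points, but it acquires a dense set of points after a surjective change of base. One argues with these points and then descends the result.

We work with the open $G$-equivariant family $r:G\to X$. Its equivariant "points" are cosets of isotropy groups lying over a cross-section of the orbits. The change of base that supplies enough of them is the passage from the topology of $X$ to its Borel structure. Summing Haar measures over these points gives invariant Borel families of measures (§3).

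Unlike the open surjections in [He], this change of base comes with no general descent theorem. Our main task is to prove one for invariant measures (Theorem 6.1), by alternating two steps.

1. An invariant Borel family can be replaced by a continuous, almost invariant one that obeys nearly the same linear inequalities (§4). The use of Hahn–Banach here is modelled on Renault's proof that amenability is a Borel property [R3], which assumes a Haar system.
2. An almost invariant continuous family is uniformly close to an exactly invariant Borel family (§5).

The second step makes the iteration converge uniformly, to a limit that is both continuous and exactly invariant. No locale theory is needed to read the proof.

### Tools

Besides standard measure theory and the existence and uniqueness of Haar measure on groups, we use three results.

* **Blanchard's theorem** [B, Prop. 3.9], [W, Lemma 2.3]. Let $\pi:Z\to X$ be a continuous open surjection of second countable locally compact Hausdorff spaces. There are Radon measures $\beta^u$ with support $\pi^{-1}(u)$ such that $u\mapsto\beta^u(f)$ is continuous for all $f\in C_c(Z)$.
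* **Lusin–Novikov** [K2, 18.10]. A Borel subset of a product of two Polish spaces with countable vertical sections has Borel projection.
* **Souslin** [K2, 14.12]. A map of standard Borel spaces with analytic graph is Borel.

## 2. Working near the unit space

Until the last part of §7, $G$ is second countable and $r$ is open. Functions are real valued.

**Lemma 2.1.** *The unit space has a Hausdorff open neighbourhood $U=U^{-1}$ in $G$.*

*Proof.* Choose a locally finite closed cover $(C_i)$ of $X$ with each $C_i$ contained in a Hausdorff open set $W_i\subset G$. The set
$$U_0=G\setminus\bigcup_i\big(r^{-1}(C_i)\setminus W_i\big)$$
is open and contains $X$. Two points of $U_0$ with different ranges are separated using $r$. Two points with the same range lie in a common $W_i$. So $U_0$ is Hausdorff, and we take $U=U_0\cap U_0^{-1}$. ∎

Fix such a $U$; for Hausdorff $G$ one may take $U=G$. Put $U^u=U\cap G^u$, and note that $X$ is closed in $U$. Functions on $U$ are extended by zero, but their supports are always taken in $U$. Fix a compatible metric $d$ on $U$ whose closed balls are compact, and set
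$$V_n=\{g\in U: d(g,r(g))<1/n,\ d(g^{-1},s(g))<1/n\}.$$
These form a decreasing sequence of symmetric open neighbourhoods of $X$.

**Lemma 2.2.** *Let $K\subset O\subset U$ with $K$ compact and $O$ open. Let $f\in C(U)$ and $\eta>0$. For all large $n$ we have $KV_n^3\subset O$, and $|f(ya)-f(y)|\le\eta$ for all composable $y\in K$, $a\in V_n^3$.*

*Proof.* If $n_k\to\infty$, $a_k\in V_{n_k}$ and $r(a_k)\to v\in X$, then $a_k\to v$, and hence $s(a_k)\to v$. Applying this three times gives the same statement for $a_k\in V_{n_k}^3$. Given a sequence of counterexamples $(y_k,a_k)$, we may assume $y_k\to y\in K$. Then $a_k\to s(y)$ and $y_ka_k\to y$, a contradiction. ∎

For a neighbourhood $V$ of $X$, call $N\subset G$ *$V$-small* if $y^{-1}z\in V$ whenever $y,z\in N$ and $r(y)=r(z)$. By continuity, every point has a $V$-small open neighbourhood.

A *test sequence* on a second countable locally compact Hausdorff space $Z$ is a sequence in $C_c(Z)$ with two properties:

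* every $f\in C_c(Z)$ is a uniform limit of terms supported in a common compact set;
* on every compact set, some nonnegative term equals $1$.

Test sequences exist by separability.

### Systems

A *system* is a family $\lambda=(\lambda^u)_{u\in X}$ of positive, possibly zero, Radon measures on $U$ with $\lambda^u$ concentrated on $U^u$. Write $\lambda(f)$ for the function $u\mapsto\lambda^u(f)$. We call $\lambda$:

* *continuous* if $\lambda(f)$ is continuous for all $f\in C_c(U)$;
* *bounded Borel* if $\lambda(f)$ is bounded and Borel for all $f\in C_c(U)$;
* *invariant* if the $\lambda^u$ extend to Radon measures on the $G^u$ satisfying (H2).

The function $\lambda(f)$ vanishes off $r(\operatorname{supp}f)$, so continuous systems are bounded Borel. For a bounded Borel system, $\lambda(f)$ is Borel for every Borel $f\ge0$, by the monotone class theorem. The extension of an invariant system is unique, because the sets $gU^{s(g)}$, $g\in G^u$, cover $G^u$. We denote it by the same letter.

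We often use the following fact.

**(T)** Let $P$ be locally compact Hausdorff and $\pi:P\to X$ continuous. A continuous compactly supported function $\Phi$ on the closed set $\{(p,z)\in P\times U:\pi(p)=r(z)\}$ extends, by Tietze's theorem, to an element of $C_c(P\times U)$. Consequently $p\mapsto\int\Phi(p,z)\,d\lambda^{\pi(p)}(z)$ is continuous for every continuous system $\lambda$.

Put
$$E=\{(y,w)\in U\times U: r(y)=r(w),\ y^{-1}w\in U\}.$$
For $F\in C_c(E)$, extended by zero, define the *defect*
$$\Delta_F\lambda(y)=\int F(y,yz)\,d\lambda^{s(y)}(z)-\int F(y,w)\,d\lambda^{r(y)}(w),\qquad y\in U.$$
Both integrands are of the type in (T), with $P=U$. Indeed, each is continuous on an open subset of the relevant Hausdorff fibre product and vanishes off a compact subset of that open set.

**Lemma 2.3.** *A system $\lambda$ is invariant if and only if $\Delta_F\lambda=0$ for all $F\in C_c(E)$. The extension of an invariant continuous system satisfies (H3).*

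*Proof.* By Tietze's theorem, the functions $F(y,\cdot)$ exhaust $C_c(U^{r(y)}\cap yU^{s(y)})$. So the vanishing of all defects means that
$$y\lambda^{s(y)}=\lambda^{r(y)}\quad\text{on }U^{r(y)}\cap yU^{s(y)},\qquad y\in U.\tag{2.1}$$
This is clearly necessary for invariance.

Conversely, assume (2.1). For $g\in G^u$, the measure $g\lambda^{s(g)}$ is defined on the open subset $gU^{s(g)}$ of $G^u$. If $z$ lies in this subset, then (2.1) for $y=g^{-1}z$ shows that $g\lambda^{s(g)}=z\lambda^{s(z)}$ near $z$. Hence these measures agree on overlaps and glue to a Radon measure on $G^u$. Taking $g=u$ shows that it extends $\lambda^u$. Left translations permute the pieces, so (H2) holds.

Now suppose $\lambda$ is also continuous. By a partition of unity, it suffices to check (H3) for $f\in C_c(N)$ with $N$ open, Hausdorff and $U$-small. For $y\in N$,
$$\lambda^{r(y)}(f)=\int_U f(yz)\,d\lambda^{s(y)}(z).$$
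Let $y$ range over a compact set $P\subset N$. The integrand is continuous on the open set where $yz\in N$, and it vanishes off the compact subset
$$\{(y,y^{-1}w):y\in P,\ w\in\operatorname{supp}f,\ r(y)=r(w)\}.$$
By (T), $\lambda(f)\circ r$ is continuous on $P$, and hence on $N$. Since $r$ is open, $\lambda(f)$ is continuous on the open set $r(N)$. It vanishes off the compact subset $r(\operatorname{supp}f)$, so it is continuous on $X$. ∎

The proof of Lemma 2.3 uses no countability assumption once $U$ is given.

## 3. Enough points over the Borel base

Call $S\subset X$ *$V$-separated* if every $g\in V$ with $r(g),s(g)\in S$ satisfies $r(g)=s(g)$. We record two facts about a Borel set $S$ that is $V_k$-separated for some $k$.

**(S1)** *For compact $K\subset G$ and $u\in X$, the set $S\cap s(K\cap G^u)$ is finite.* Indeed, $K$ is covered by finitely many $V_k$-small sets, and each contributes at most one point. In particular, $S$ meets each orbit in a countable set.

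**(S2)** *For open $W\subset G$, the set $r(W\cap s^{-1}(S))$ is Borel.* Indeed, $(r,s)(W)$ is $\sigma$-compact. Thus $(r,s)(W)\cap(X\times S)$ is Borel with countable sections, and Lusin–Novikov applies.

The next lemma is a form of the lacunary section theorem of Feldman–Hahn–Moore, Kechris and Ramsay [FHM, K1, Ra]. We give a direct proof of the version we need.

**Lemma 3.1.** *Let $V=V_n$. There is a $V$-separated Borel set $T\subset X$ such that every $v\in X$ is the range of some $g\in V^2$ with $s(g)\in T$.*

*Proof.* Let $(p_i)$ be dense in $X$. Define a linear order $<_i$ on $X$ by comparing the sequences
$$\big(d(x,p_i),\,d(x,p_1),\,d(x,p_2),\dots\big)$$
lexicographically. This relation is $F_\sigma$ in $X\times X$. Every nonempty compact set has a least element, obtained by minimising the coordinates successively. Put
$$D_{i,k}=X\setminus r\big(\{g\in V_k:s(g)<_i r(g)\}\big).$$
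The set removed is $\sigma$-compact, so $D_{i,k}$ is Borel. It is $V_k$-separated because $V_k$ is symmetric. Let $D=\bigcup_{i,k}D_{i,k}$.

*Step 1: every $v\in X$ is the range of some $w\in V$ with $s(w)\in D$.* Choose $\eta>0$ such that the compact set $B=\{g\in U^v:d(g,v)\le\eta\}$ lies in $V$. Let $B^\circ=\{g\in U^v:d(g,v)<\eta\}$, and let $H$ be the isotropy group at $v$. The set $HB^\circ$ is open in $G^v$ and contains $H$. Hence $Z=s(B\setminus HB^\circ)$ is compact and does not contain $v$.

Choose $i$ with $d(p_i,v)<d(p_i,x)$ for all $x\in Z$, and let $t$ be the $<_i$-least element of $s(B)$. Since $v\in s(B)$, we have $t\notin Z$. Thus $t\in s(HB^\circ)=s(B^\circ)$, say $t=s(w)$ with $w\in B^\circ$. By Lemma 2.2, $wV_k\subset B^\circ$ for some $k$. For $g\in V_k\cap G^t$ we then have $s(g)=s(wg)\in s(B)$, so $s(g)<_it$ is impossible. Hence $t\in D_{i,k}$.

*Step 2: $D$ is a countable union of $V$-separated Borel sets.* Let $V'=\{g\in V:r(g)\ne s(g)\}$, an open set. For $O$ in a countable base of $X$, the set
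$$(D_{i,k}\cap O)\setminus r\big(V'\cap s^{-1}(D_{i,k}\cap O)\big)$$
is $V$-separated, and it is Borel by (S2). These sets cover $D_{i,k}$. Indeed, for $t\in D_{i,k}$ the set $V\cap G^t$ lies in a compact ball. So $D_{i,k}\cap s(V\cap G^t)$ is finite by (S1), and some $O$ meets it exactly in $t$.

*Step 3.* Enumerate the sets of Step 2 as $S_1,S_2,\dots$. Put $T_1=S_1$ and
$$T_{j+1}=T_j\cup\Big(S_{j+1}\setminus r\big(V\cap s^{-1}(T_j)\big)\Big).$$
By induction and (S2), each $T_j$ is $V$-separated and Borel. So is $T=\bigcup_j T_j$. Every point of $D$ is the range of an arrow in $V$ with source in $T$. Together with Step 1 this proves the lemma. ∎

Let $H_t$ be the isotropy group at $t$. For $V=V_n$, the set $V\cap H_t$ is a relatively compact open neighbourhood of the identity in $H_t$. Let $m_t$ be the left Haar measure on $H_t$ with $m_t(V\cap H_t)=1$. Let $\mathcal M(U)$ be the Polish space of positive Radon measures on $U$ with the vague topology.

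**Lemma 3.2.** *The map $t\mapsto m_t|_U$ from $X$ to $\mathcal M(U)$ is Borel.*

*Proof.* Let $(F_j)$ be a test sequence on $E$. By Lemma 2.3, applied to the group $H_t$ and the neighbourhood $U\cap H_t$, the graph consists of the pairs $(t,m)$ such that:

1. $m$ is concentrated on $U\cap H_t$;
2. $m(V)=1$;
3. $\int F_j(y,yz)\,dm(z)=\int F_j(y,w)\,dm(w)$ for all $j$ and all $y\in U\cap H_t$.

Condition 1 says that $\int f(z)\big(d(r(z),t)+d(s(z),t)\big)\,dm(z)=0$ for all $f\in C_c(U)$. It therefore defines a closed set $A\subset X\times\mathcal M(U)$. Condition 2 is Borel.

After extending the integrands as in (T), both sides of condition 3 are jointly continuous in $(m,y)$. Fix $j$, $k$ and a compact set $K\subset U$. The triples $(t,m,y)\in A\times K$ with $y\in H_t$ for which the two sides differ by at least $1/k$ form a closed set. Its projection to $A$ is closed because $K$ is compact. So condition 3 defines a $G_\delta$ subset of $A$. The graph is Borel, and Souslin's theorem applies. ∎

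**Proposition 3.3.** *Let $0\le\varphi\in C_c(U)$ be strictly positive on a compact set $C\subset X$. There are an invariant bounded Borel system $\nu$ and a constant $c>0$ with $\nu(\varphi)\ge c$ on $C$.*

*Proof.* By Lemma 2.2, choose $c>0$ and $V=V_n$ such that $CV^3\subset U$ and $\varphi\ge c$ on $CV^3$. Take $T$ and $m_t$ as above. Define a measure on $G^u$ by the countable sum
$$\nu^u=\sum_{t\in T\cap s(G^u)}g_t\,m_t,$$
where $g_t$ is any arrow with source $t$ and range $u$. By left invariance of $m_t$, the choice of $g_t$ does not matter. Hence (H2) holds.

Let $N$ be open and $V$-small, and put $A=N\cap s^{-1}(T)$. If $u\notin r(A)$, then $\nu^u(N)=0$. If $y\in A\cap G^u$, then separation gives $A\cap G^u\subset y(V\cap H_{s(y)})$. Thus $\nu^u(N)\le1$ for all $u$. So the $\nu^u$ are Radon and uniformly bounded on each compact set.

Suppose also that $N\subset U$ and $f\in C_c(N)$. For $y\in A$,
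$$\nu^{r(y)}(f)=q(y):=\int_V f(yh)\,dm_{s(y)}(h).$$
The function $q$ is Borel by Lemma 3.2, and $r(A)$ is Borel by (S2). The graph of $\nu(f)$ over $r(A)$ is the analytic set $(r,q)(A)$, and $\nu(f)=0$ elsewhere. So $\nu(f)$ is Borel. A partition of unity gives the same for every $f\in C_c(U)$.

Finally, for $v\in C$ take $g\in V^2\cap G^v$ with $t=s(g)\in T$. Then $\nu^v(\varphi)\ge\int_V\varphi(gh)\,dm_t(h)\ge c$. ∎

## 4. From Borel solutions to continuous approximate solutions

A *constraint* on a system $\lambda$ is an inequality of the form
$$A\lambda(p):=\sum_{l=1}^k\int\Phi_l(p,z)\,d\lambda^{\pi_l(p)}(z)\ \ge\ h(p)\qquad(p\in P).$$
Here $P$ is compact metrizable, $h\in C(P)$, the maps $\pi_l:P\to X$ are continuous, and $\Phi_l\in C_c(P\times U)$. We say that $\lambda$ satisfies the constraint *up to $\varepsilon$* if $A\lambda\ge h-\varepsilon$.

Finitely many constraints combine into one by taking the disjoint union of the spaces $P$. An equality is a pair of constraints. By (T), the equation $\Delta_F\lambda=0$ is a constraint, with $P$ the first projection of $\operatorname{supp}F$.

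**Lemma 4.1.** *Suppose that a bounded Borel system $\mu$ satisfies a constraint. Then for every $\varepsilon>0$, some continuous system satisfies it up to $\varepsilon$.*

*Proof.* Suppose not. Then the convex set $\{A\lambda-h+\varepsilon:\lambda\text{ continuous}\}\subset C(P)$ misses the open cone of strictly positive functions. By the Hahn–Banach theorem there is a probability measure $\sigma$ on $P$ with
$$\int A\lambda\,d\sigma\le\int h\,d\sigma-\varepsilon\le\int A\mu\,d\sigma-\varepsilon\tag{4.1}$$
for every continuous $\lambda$.

Put $\tau=\sum_l(\pi_l)_*\sigma$. Let $K\subset U$ be compact with all $\Phi_l$ supported in $P\times K$, and let $K'$ be a compact neighbourhood of $K$ in $U$. Set $M=\sup_u\mu^u(K')$ and $B=\max_l\|\Phi_l\|_\infty$.

Fix $\eta>0$. Choose finitely many $0\le\theta_j\in C_c(U)$, supported in $K'$, whose sum is at most $1$ and equals $1$ on $K$. By uniform continuity we may arrange that each $\Phi_l(p,\cdot)$ oscillates by at most $\eta$ on each $\operatorname{supp}\theta_j$.

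Apply Blanchard's theorem to $r:U\to X$ to get a continuous system $\beta$ with $\operatorname{supp}\beta^u=U^u$. On the open set
$$O_j=r(\{\theta_j>0\})=\{\beta(\theta_j)>0\}$$
we have a continuous family of probability measures $\beta_j^u=\theta_j\beta^u/\beta^u(\theta_j)$. Put $\beta_j^u=0$ off $O_j$.

The bounded Borel function $a_j=\mu(\theta_j)$ vanishes off $O_j$. The measures $\theta_j\mu^u$ and $a_j(u)\beta_j^u$ have the same mass and are carried by $\operatorname{supp}\theta_j$. Hence the system $\tilde\mu=\sum_ja_j\beta_j$ satisfies $|A\tilde\mu-A\mu|\le kM\eta$.

Choose $0\le b_j\in C_c(O_j)$ with $\sum_j\int|a_j-b_j|\,d\tau\le\eta$. Then $\lambda=\sum_jb_j\beta_j$ is a continuous system, and
$$\Big|\int(A\lambda-A\mu)\,d\sigma\Big|\le(kM+B)\eta.$$
For small $\eta$ this contradicts (4.1). ∎

## 5. Almost invariant systems are close to invariant ones

**Lemma 5.1.** *Let $\mathcal F\subset C_c(U)$ be finite, and let $L\subset U$ be a compact set whose interior contains the supports of all $f\in\mathcal F$. Let $M,\varepsilon>0$. There are $\delta>0$ and a constraint $\mathcal D$, satisfied by every invariant system, with the following property.*

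*If a continuous system $\lambda$ satisfies $\mathcal D$ up to $\delta$ and $\sup_u\lambda^u(L)\le M$, then there is an invariant bounded Borel system $\mu$ with*
$$\|\mu(f)-\lambda(f)\|_\infty\le\varepsilon\qquad(f\in\mathcal F).$$

*Proof.* Let $K$ be the union of the supports of the $f\in\mathcal F$. By Lemma 2.2, choose $V=V_n$ with $KV\subset L$, $LV\subset U$, and
$$|f(wa)-f(w)|\le\frac{\varepsilon}{2M}\qquad(f\in\mathcal F,\ w\in L,\ a\in V\cap G^{s(w)}).\tag{5.1}$$
Choose $0\le\varphi\in C_c(V)$, strictly positive on $s(L)$, with $\varphi(g^{-1})=\varphi(g)$. Proposition 3.3 gives an invariant bounded Borel system $\nu$ and $c>0$ such that $\rho:=\nu(\varphi)\ge c$ on $s(L)$. By invariance and symmetry,
$$\rho(s(w))=\int_U\varphi(y^{-1}w)\,d\nu^u(y)\qquad(w\in L\cap G^u).\tag{5.2}$$
Here the integrand vanishes unless $y\in wV\subset U$.

*Choice of $\mathcal D$ and $\delta$.* Although $\rho$ is only Borel, the restrictions of $\rho\circ s$ to the sets $L\cap G^u$ come from a compact family of continuous functions, as we now show.

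Consider $(y,w)\mapsto\varphi(y^{-1}w)$ on the closed subset $\{(y,w)\in U\times L:r(y)=r(w)\}$ of $U\times U$. It is continuous on the relatively open part lying in $E$. It vanishes off the compact subset of that part consisting of the pairs $(wa,w)$ with $w\in L$, $a\in\operatorname{supp}\varphi$. So it is continuous with compact support, and it extends to some $\Psi\in C_c(U\times U)$. Put
$$R_u(w)=\int\Psi(y,w)\,d\nu^u(y).$$
Since $\nu$ is bounded, the functions $R_u$ are uniformly bounded and equicontinuous, with a common compact support. By Arzelà–Ascoli, their closure $\mathcal R$ in $C_0(U)$ is compact. By (5.2),
$$R_u(w)=\rho(s(w))\ge c\qquad(w\in L\cap G^u).\tag{5.3}$$

For $f\in\mathcal F$ and $R\in\mathcal R$, define
$$F_{f,R}(y,w)=\frac{f(y)\,\varphi(y^{-1}w)}{\max(R(w),c)}\qquad((y,w)\in E).$$
These functions are jointly continuous in $(R,y,w)$. They are supported in the compact subset of $E$ consisting of the pairs $(y,yz)$ with $y\in K$, $z\in\operatorname{supp}\varphi$. By (T), the equations
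$$\Delta_{F_{f,R}}\lambda(y)=0\qquad\big((f,R,y)\in\mathcal F\times\mathcal R\times K\big)$$
form a constraint. This is $\mathcal D$, and every invariant system satisfies it. Choose $\delta>0$ with $\delta\sup_u\nu^u(K)\le\varepsilon/2$. Neither choice depends on $\lambda$.

*Construction of $\mu$.* Given $\lambda$ as in the statement, put
$$\alpha(v)=\int\frac{\varphi(z)}{\max(\rho(s(z)),c)}\,d\lambda^v(z),\qquad \mu^u=(\alpha\circ s)\,\nu^u.$$
The function $\alpha$ is nonnegative, bounded and Borel. Since left translations preserve $s$, the system $\mu$ is invariant and bounded Borel.

*The estimate.* Fix $u\in X$ and $f\in\mathcal F$, and let $F=F_{f,R_u}$. Let $y\in K\cap G^u$. If $z\in G^{s(y)}$ and $\varphi(z)\ne0$, then $yz\in L\cap G^u$, so $R_u(yz)=\rho(s(z))$ by (5.3). Therefore
$$f(y)\,\alpha(s(y))=\int F(y,yz)\,d\lambda^{s(y)}(z).$$
By hypothesis, this differs from $\int F(y,w)\,d\lambda^u(w)$ by at most $\delta$. Integrate over $y\in K$ with respect to $\nu^u$. Fubini's theorem and (5.3) give
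$$\Big|\mu^u(f)-\int_L f^\natural\,d\lambda^u\Big|\le\frac\varepsilon2,\qquad
f^\natural(w):=\frac1{\rho(s(w))}\int f(y)\,\varphi(y^{-1}w)\,d\nu^u(y).$$
By (5.2), $f^\natural(w)$ is the average of $f$ against a probability measure on $wV$. So (5.1) gives $|f^\natural-f|\le\varepsilon/(2M)$ on $L\cap G^u$. Since $f$ vanishes off $L$ and $\lambda^u(L)\le M$, we conclude that $|\mu^u(f)-\lambda^u(f)|\le\varepsilon$. ∎

## 6. The descent theorem

**Theorem 6.1.** *Let $\mu$ be an invariant bounded Borel system. Suppose we are given:*

* *a closed invariant set $Y\subset X$, possibly empty, such that $\mu(f)|_Y$ is continuous for all $f\in C_c(U)$;*
* *a compact set $C\subset X$, and functions $f_1,\dots,f_k\in C_c(U)$ and $h_1,\dots,h_k\in C(C)$, $k\ge0$, with $\mu(f_j)\ge h_j$ on $C$.*

*Then for every $\varepsilon>0$ there is an invariant continuous system $\lambda$ such that $\lambda^u=\mu^u$ for $u\in Y$, and $\lambda(f_j)\ge h_j-\varepsilon$ on $C$ for $j\le k$.*

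*Proof.* Extend $f_1,\dots,f_k$ to a test sequence $(f_j)$ on $U$, and let $(F_j)$ be a test sequence on $E$. Put $\varepsilon_n=2^{-n-1}\varepsilon$ and $\mu_1=\mu$.

For $n\ge1$ we construct continuous systems $\lambda_n$, and invariant bounded Borel systems $\mu_{n+1}$ equal to $\mu$ over $Y$, such that:

* **(a)** $|\Delta_{F_j}\lambda_n|\le\varepsilon_n$ for $j\le n$;
* **(b)** $|\lambda_n(f_j)-\mu(f_j)|\le\varepsilon_n$ on $Y$ for $j\le k+n$;
* **(c)** if $n=1$, then $\lambda_1(f_j)\ge h_j-\varepsilon_1$ on $C$ for $j\le k$;
* **(d)** if $n\ge2$, then $\|\lambda_n(f_j)-\lambda_{n-1}(f_j)\|_\infty\le\varepsilon_{n-1}+\varepsilon_n$ for $j\le k+n-1$;
* **(e)** $\|\mu_{n+1}(f_j)-\lambda_n(f_j)\|_\infty\le\varepsilon_n$ for $j\le k+n$.

Suppose $\mu_n$ has been constructed, together with $\lambda_{n-1}$ if $n\ge2$. Let $\mathcal F=\{f_1,\dots,f_{k+n}\}$, and let $L\subset U$ be a compact neighbourhood of the supports of these functions. Choose $0\le\chi\in C_c(U)$ equal to $1$ on $L$, and put $M=1+\|\mu_n(\chi)\|_\infty$. Lemma 5.1, applied to $\mathcal F,L,M,\varepsilon_n$, gives $\delta$ and $\mathcal D$.

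Consider the following conditions on an unknown system $\kappa$:

1. $\mathcal D$, and $\kappa(\chi)\le M-1$;
2. $\Delta_{F_j}\kappa=0$ for $j\le n$;
3. $\kappa(f_j)=\mu(f_j)$ on $Y$ for $j\le k+n$;
4. if $n=1$: $\kappa(f_j)\ge h_j$ on $C$ for $j\le k$;
5. if $n\ge2$: $|\kappa(f_j)-\lambda_{n-1}(f_j)|\le\varepsilon_{n-1}$ for $j\le k+n-1$.

These are finitely many constraints. Indeed, $\mu(f_j)|_Y$ and $\lambda_{n-1}(f_j)$ are continuous, and the conditions on $\kappa(\chi)$ and $\kappa(f_j)$ in 1, 3 and 5 hold automatically outside a compact subset of $X$.

The system $\mu_n$ satisfies all of them, the last by (e) at the previous stage. By Lemma 4.1, some continuous system $\lambda_n$ satisfies them up to $\min(1,\delta,\varepsilon_n)$. This gives (a)–(d), and also $\sup_u\lambda_n^u(L)\le M$.

By Lemma 5.1, there is an invariant bounded Borel system $\mu'$ with $\|\mu'(f)-\lambda_n(f)\|_\infty\le\varepsilon_n$ for $f\in\mathcal F$. Let $\mu_{n+1}$ equal $\mu$ over $Y$ and $\mu'$ elsewhere. It is bounded Borel, and it is invariant because $Y$ is invariant. By (b), it satisfies (e). This completes the construction.

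By (d), the sequence $\lambda_n(f_j)$ converges uniformly for each $j$. Since $(f_j)$ is a test sequence, it follows that $\sup_{n,u}\lambda_n^u(K)<\infty$ for every compact $K\subset U$. Consequently $\lambda_n(f)$ converges uniformly for every $f\in C_c(U)$. By the Riesz representation theorem, the limits define a continuous system $\lambda$.

By (T), $\Delta_F\lambda_n\to\Delta_F\lambda$ pointwise. So (a) gives $\Delta_{F_j}\lambda=0$ for all $j$, and hence $\Delta_F\lambda=0$ for all $F\in C_c(E)$. Thus $\lambda$ is invariant by Lemma 2.3. By (b), it agrees with $\mu$ over $Y$. By (c) and (d), for $j\le k$ we have
$$\lambda(f_j)\ge h_j-2\sum_{n\ge1}\varepsilon_n=h_j-\varepsilon\quad\text{on }C.\qquad∎$$

## 7. Proofs of the main theorems

### Theorem A for second countable groupoids

Necessity was shown in §1, so suppose $r$ is open. Write $X$ as an increasing union of compact sets $C_n$. Choose $0\le\varphi_n\in C_c(V_n)$ strictly positive on $C_n$.

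Proposition 3.3 gives an invariant bounded Borel system whose value on $\varphi_n$ is at least some $c>0$ on $C_n$. Apply Theorem 6.1 with $Y=\emptyset$, $f_1=\varphi_n$, $h_1=c$ and $\varepsilon=c/2$. We obtain an invariant continuous system $\lambda_n$ with $\lambda_n(\varphi_n)>0$ on $C_n$.

Let $(f_j)$ be a test sequence on $U$. Choose $t_n>0$ with $t_n\|\lambda_n(f_j)\|_\infty\le2^{-n}$ for $j\le n$. For every $f\in C_c(U)$, the function $|f|$ is bounded by a multiple of some $f_j$, so $\sum_nt_n\lambda_n(f)$ converges uniformly. Thus $\lambda=\sum_nt_n\lambda_n$ is a continuous system with vanishing defects. By Lemma 2.3, its extension satisfies (H2) and (H3).

Fix $u\in X$. For all large $n$ we have $\lambda^u(V_n)>0$, and $V_n\cap G^u$ lies in the ball of radius $1/n$ about $u$. Hence $u\in\operatorname{supp}\lambda^u$. By (H2), every $g=g\cdot s(g)$ lies in $\operatorname{supp}\lambda^{r(g)}$. This is (H1). ∎

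### Theorem B

Let $\kappa$ be a Haar system on $G|_Y$. Put $\mu^u=\kappa^u$ for $u\in Y$, and $\mu^u=0$ otherwise. Restricted to $U$, this is an invariant bounded Borel system, and each $\mu(f)|_Y$ is continuous.

Theorem 6.1, with $k=0$, gives an invariant continuous system $\lambda$ equal to $\mu$ over $Y$. Since $Y$ is invariant, its extension satisfies $\lambda^u=\kappa^u$ on all of $G^u$ for $u\in Y$.

Let $\lambda'$ be a Haar system on $G$, and let $b\ge0$ be a continuous function on $X$ with zero set $Y$. The family $\lambda+(b\circ s)\lambda'$ satisfies (H2) and (H3). For $u\in Y$ it equals $\kappa^u$. For $u\notin Y$ it has full support, because $b\circ s>0$ on $G^u$. ∎

### Theorem A in general

Let $G$ be locally second countable, with $X$ paracompact and $r$ open. A paracompact locally compact Hausdorff space is a disjoint union of open $\sigma$-compact sets; write $X=\bigsqcup_iX_i$ in this way.

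Cover $X_i$ by countably many second countable Hausdorff open subsets of $r^{-1}(X_i)\cap s^{-1}(X_i)$, and let $G_i$ be the subgroupoid they generate. Since $r$ is open, products of open sets are open, so $G_i$ is open. It is also $\sigma$-compact, and therefore second countable. By the case already proved, it has a Haar system.

Choose a neighbourhood $U_i\subset G_i$ of $X_i$ as in Lemma 2.1. Then $U=\bigsqcup_iU_i$ is a symmetric Hausdorff open neighbourhood of $X$. The restrictions of the Haar systems to the $U_i$ form a continuous system on $U$ with vanishing defects. Lemma 2.3 extends it to a family on $G$ satisfying (H2) and (H3). Each unit lies in the support of its measure, so (H1) follows as before. ∎

**Remark.** Neither hypothesis in the second part of Theorem A can be dropped. Deitmar's example has compact unit space. The tangent bundle of a smooth long line, viewed as a bundle of groups, is locally second countable with open range map. A Haar system on it would give a continuous Riemannian metric on the long line, which is not metrizable.
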